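\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\St}{\mathsf{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Correlation length for level sets of the free field]{Finite level-set clusters of the Gaussian free field: existence of the correlation length in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be the Gaussian free field on $\Z^d$, $d\geq4$, and let $h_*$ be the critical level for percolation of $\{\varphi\geq h\}$. We study the truncated connectivity function
$$
\tau_h(F):=\PP\bigl(F\text{ lies in a single finite cluster of }\{\varphi\geq h\}\bigr).
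$$

We prove that for every $h\neq h_*$ there is a norm $\nu_h$, continuous in $h$, such that $\log\tau_h(\{0,x\})=-\nu_h(x)+O(|x|^{24/25})$. In particular the correlation length exists throughout the supercritical phase, where exponential bounds were known with different constants on the two sides.

In both phases we then show that the decay rate for $k$ points is the $\nu_h$-length of their Steiner tree, and that the shape of a large finite cluster satisfies a large deviation principle whose rate function is the $\nu_h$-length.
\end{abstract}

\maketitle

\section*{Introduction}

Let $g(x,y)$ be the Green function of the discrete-time simple random walk on $\Z^d$, $d\geq3$. The \textit{Gaussian free field} is the centered Gaussian field $\{\varphi_x\}_{x\in\Z^d}$ with covariance $g$. Given a level $h\in\R$, call a site $x$ \textit{open} if $\varphi_x\geq h$ and \textit{closed} otherwise. The nearest-neighbor components of the set of open sites are the \textit{clusters}. We write $\cC(x)$ for the cluster of $x$, which is empty if $x$ is closed, and we put
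$$
h_*:=\inf\{h\,;\,\PP(|\cC(0)|=\infty)=0\}.
$$
The size of finite clusters is measured by the \textit{truncated connectivity function} of a finite nonempty set $F\subset\Z^d$,
$$
\tau_h(F):=\PP(F\subset A\text{ for some finite cluster }A),
$$
and by the truncated one-arm probability
$$
R_h(N):=\PP\bigl(\cC(0)\text{ is finite and contains a site }x\text{ with }|x|_\infty=N\bigr).
$$
If $-N^{-1}\log R_h(N)$ has a limit, its inverse is the \textit{correlation length}.

This model is a basic example of percolation with non-summable correlations. Its rigorous study goes back to Bricmont, Lebowitz and Maes \cite{BLM}, and $0<h_*<\infty$ in every dimension $d\geq3$ \cite{RS,DPR}. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} proved that the transition is sharp: $R_h$ decays at least stretched exponentially for all $h\neq h_*$. Goswami, Rodriguez and Severo \cite{GRS} then showed that, for all $h\neq h_*$,
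\begin{equation}\label{known}
\begin{aligned}
&\log R_h(N)\sim-\frac{\pi}{6}(h-h_*)^2\frac{N}{\log N}&&\text{if }d=3,\\
&e^{-CN}\leq R_h(N)\leq e^{-cN}&&\text{if }d\geq4.
\end{aligned}
\end{equation}
Panagiotis and Severo \cite{PS} proved that the capacity of a finite cluster has an exponential tail.

For $d\geq4$, the bounds \eqref{known} do not say whether there is an exact rate. If $h>h_*$, all clusters are finite and the events above are increasing. The FKG inequality then makes the two-point function supermultiplicative, so its rate exists. If $h<h_*$, the events are not monotone. For Bernoulli percolation this difficulty was overcome by Chayes, Chayes, Grimmett, Kesten and Schonmann \cite{CCGKS}, using independence. For the free field, to our knowledge, the existence of the correlation length has remained open at every supercritical level.

A related problem is to describe the shape of a large finite cluster. For subcritical Bernoulli percolation, Kovchegov and Sheffield \cite{KS} and Couronn\'e \cite{Cou} proved a large deviation principle whose rate is a length. Upper bounds of this kind rest on the van den Berg--Kesten inequality, which is not available for the free field. We know of no such result for the free field in either phase.

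We solve both problems for $d\geq4$. Throughout, $|\cdot|$, $\dist$ and $\diam$ refer to the $\ell^1$ norm. Given a norm $\nu$ and a finite set $F\subset\R^d$, the \textit{Steiner length} $\St_\nu(F)$ is the least total $\nu$-length of a tree with straight edges whose vertex set contains $F$. Our results are the next two theorems.

\begin{thm}\label{main}
Let $d\geq4$ and $h\neq h_*$. There is a norm $\nu_h$ on $\R^d$ with the following properties.\\
\textbf{I. } For every $x\in\Z^d\setminus\{0\}$,
$$
\bigl|\log\tau_h(\{0,x\})+\nu_h(x)\bigr|\leq C|x|^{24/25}.
$$
Moreover, with $\xi(h):=1/\nu_h(e_1)\in(0,\infty)$, for every $N\geq1$,
$$
\bigl|\log R_h(N)+N/\xi(h)\bigr|\leq CN^{24/25}.
$$
\textbf{II. } For every $k\geq2$ and every set $F\subset\Z^d$ of $k$ points,
$$
\bigl|\log\tau_h(F)+\St_{\nu_h}(F)\bigr|\leq C_k(\diam F)^{24/25}.
$$
\textbf{III. } The constants are uniform for $h$ in compact subsets of $\R\setminus\{h_*\}$. For every $x$, the function $h\mapsto\nu_h(x)$ is continuous on $\R\setminus\{h_*\}$.
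\end{thm}

Let $\mathcal K$ be the space of nonempty compact subsets of $\R^d$ with the Hausdorff metric, and let $\mathcal H^1_\nu$ be the one-dimensional Hausdorff measure associated with a norm $\nu$. For $K\in\mathcal K$ put $I_h(K):=\mathcal H^1_{\nu_h}(K)$ if $K$ is connected and contains $0$, and $I_h(K):=\infty$ otherwise.

\begin{thm}\label{ldp}
Let $d\geq4$ and $h\neq h_*$. The measures
$$
\mu_N(\cdot):=\PP\bigl(0<|\cC(0)|<\infty,\ N^{-1}\cC(0)\in\cdot\,\bigr)
$$
satisfy the large deviation principle on $\mathcal K$ with speed $N$ and good rate function $I_h$.
\end{thm}

We have not optimized the exponent $24/25$, and we make no claim at $h=h_*$.

The only percolation estimate we use is the theorem of \cite{PS}. It lets us assume that a finite cluster of diameter $N$ has capacity $O(N)$. In dimension $d\geq4$ such a set is thin, in three senses: it can be moved off another such set by a translation of size $o(N)$; the fields on two separated such sets are almost independent; and it can be cut by closing few sites. These facts replace the FKG and van den Berg--Kesten inequalities.

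Several ingredients come from earlier work. Subadditivity with a sublinear error goes back to de Bruijn and Erd\H{o}s \cite{dBE}; Kalbasi, Mountford and Viens \cite{KMV} used it in place of independence for a polymer in a long-memory Gaussian environment. Muirhead \cite{Mui} used maximal correlation to decouple Gaussian percolation events. We obtain the rate of convergence by extracting and recombining skeleton increments, which is a method of Alexander \cite{Ale}.

The paper is arranged as follows.

Section \ref{prelim} lists the results that we quote.

In Section \ref{geometry} we prove the geometric properties of connected sets of small capacity.

Section \ref{decoupling} contains a two-sided decoupling inequality and a bound on the cost of changing the states of a few sites.

In Section \ref{subadd} we glue clusters together. This gives an approximate sub-additivity for $-\log\tau_h$ and defines $\nu_h$.

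In Section \ref{upper} we cut clusters apart, which gives the upper bound on $\tau_h$.

Section \ref{lower} combines the two operations to prove the lower bound, and completes the proof of Theorem \ref{main}.

Theorem \ref{ldp} is deduced in Section \ref{shape}.

\section{Preliminaries}\label{prelim}
From now on $d\geq4$, and $h$ ranges over a fixed compact subset of $\R\setminus\{h_*\}$. The positive constants $c,C$ may depend on $d$, on this compact set, and on the parameters $k$ and $M$ where these occur. We drop the subscript $h$ and write
$$
u(F):=-\log\tau(F)\geq0,\qquad u(x):=u(\{0,x\}).
$$
The function $u(F)$ is translation invariant and increasing in $F$.

For $A\subset\Z^d$, let $\partial A$ be the set of sites outside $A$ with a neighbor in $A$, and let $\bar A:=A\cup\partial A$. A connected set $A$ is a cluster exactly when $A$ is open and $\partial A$ is closed.

\subsection{Potential Theory}
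The following facts are standard \cite{Law}. We have $g(x,y)\leq C(1+|x-y|)^{2-d}$. Given the field off $x$, the variable $\varphi_x$ is Gaussian with variance one, and its mean is the average of $\varphi$ over the neighbors of $x$.

For a finite set $K$, let $g_K$ be the restriction of $g$ to $K\times K$. Then
\begin{equation}\label{inverse}
g_K^{-1}=\mathrm{Id}-Q_K,
\end{equation}
where $Q_K(x,y)$ is the probability that the walk started at $x$ returns to $K$ and first does so at $y$. The matrix $Q_K$ is symmetric and substochastic. The equilibrium measure is $\mathsf e_K:=g_K^{-1}\mathbf 1\geq0$, and its total mass is the capacity $\capa(K)$. The probability that the walk started at $y$ hits $K$ is $g\mathsf e_K(y)$. Capacity is monotone and subadditive, and a box of side $L$ has capacity at most $CL^{d-2}$.

If $\mu\geq0$ is a nonzero measure with support $K'\subset K$, then $\mu(K')=\langle\mu,g\mathsf e_{K'}\rangle=\langle g\mu,\mathsf e_{K'}\rangle$. Hence
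\begin{equation}\label{caplower}
\capa(K)\geq\frac{\mu(K')}{\max_{K'}g\mu}.
\end{equation}

\begin{thm}[Panagiotis--Severo \cite{PS}]\label{PSthm}
There are constants $c,C$, uniform for $h$ in compact subsets of $\R\setminus\{h_*\}$, such that for all $t\geq0$
$$
\PP\bigl(|\cC(0)|<\infty,\ \capa(\cC(0))\geq t\bigr)\leq Ce^{-ct}.
$$
\end{thm}

\subsection{Correlation Inequalities}
The first inequality is a multi-function form of Gaussian hypercontractivity and of its reverse.

\begin{thm}[Chen--Dafnis--Paouris \cite{CDP}]\label{CDPthm}
Let $X_1,\dots,X_m$ be centered, jointly Gaussian random vectors. Let $\Sigma$ be their joint covariance matrix and $\Sigma_0$ its block-diagonal part. Let $p>0$, and let $f_1,\dots,f_m\geq0$ be measurable. If $\Sigma\leq p\Sigma_0$ as quadratic forms, then
$$
\EE\prod_if_i(X_i)\leq\prod_i\bigl(\EE f_i(X_i)^p\bigr)^{1/p}.
$$
If $\Sigma\geq p\Sigma_0$, the opposite inequality holds.
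\end{thm}

\begin{thm}[Holley--Preston \cite{Pre}]\label{Holley}
Let $p,q$ be probability densities on $\R^n$ such that $p(a\vee b)\,q(a\wedge b)\geq p(a)\,q(b)$ for all $a,b\in\R^n$. Then $p$ stochastically dominates $q$.
\end{thm}

\subsection{Length of Continua}
A continuum is a nonempty compact connected set. We refer to \cite[Section 4.4]{AT} for the following facts. The continua contained in a closed ball form a compact subset of $\mathcal K$ (Blaschke's theorem). On this subset $\mathcal H^1_\nu$ is lower semicontinuous (Go\l\k{a}b's theorem). A continuum $K$ of finite length is arcwise connected, so that $\St_\nu(F)\leq\mathcal H^1_\nu(K)$ for every finite $F\subset K$.

In a Steiner tree for $F$, vertices outside $F$ of degree one or two can be removed. So if $|F|=k\geq2$, there is an optimal tree with at most $2k-3$ edges.

\section{Constraining the Capacity and Coarse-Graining}\label{geometry}
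Here we show that a connected set of capacity $O(N)$ is essentially one-dimensional, and that only such clusters matter. The first lemma will provide small cutsets.

\begin{lem}\label{layers}
Let $f:\Z^d\to\Z$ satisfy $|f(x)-f(y)|\leq|x-y|$. Suppose that a finite set $A$ meets each of $\ell$ different level sets of $f$ in at least $b\geq1$ points. Then
$$
\capa(A)\geq c\,\ell\,b^{1/3}.
$$
In particular, $\diam A\leq C\capa(A)$ for every finite connected set $A$.
\end{lem}
\begin{proof}
We may take $b$ to be an integer. Choose $b$ points of $A$ in each of the $\ell$ level sets, and let $\mu$ be the counting measure on the chosen points. Fix a chosen point $x$ and put $J:=\lceil b^{1/3}\rceil$.

Since $d\geq4$, the chosen points $y$ with $|f(y)-f(x)|>J$ contribute at most $Cb\sum_{j>J}j^{-2}\leq Cb/J$ to $g\mu(x)$. There are at most $3Jb$ other chosen points. By comparison with a ball centered at $x$, any $n$ distinct sites contribute at most $Cn^{2/d}\leq Cn^{1/2}$. Therefore
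$$
g\mu(x)\leq Cb/J+C(Jb)^{1/2}\leq Cb^{2/3},
$$
and \eqref{caplower} gives the first claim. For the second, take $b=1$ and let $f$ be the distance to an endpoint of a diameter of $A$.
\end{proof}

\begin{lem}\label{apriori}
If $|F|\leq k$, then $c\diam F-C\leq u(F)\leq C(1+\diam F)$.
\end{lem}
\begin{proof}
The lower bound follows from Theorem \ref{PSthm} and Lemma \ref{layers}.

For the upper bound, take a connected set $A\supset F$ with at most $k(1+\diam F)$ sites, and let $K:=\bar A$. We have $g_K^{-1}\leq2\,\mathrm{Id}$ by \eqref{inverse}, and $\det g_K\leq g(0,0)^{|K|}$ by Hadamard's inequality. So the density of $\varphi|_K$ is at least $e^{-C|K|}$ on $[h,h+1]^A\times[h-1,h)^{\partial A}$. This set has volume one, and on it $A$ is a cluster.
\end{proof}

Combining Lemma \ref{apriori} with Theorem \ref{PSthm}, we find for each $k$ a constant $M$ such that
\begin{equation}\label{truncation}
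\PP\bigl(|\cC(0)|<\infty,\ \capa(\cC(0))>MN\bigr)\leq\tfrac14\tau(F)
\end{equation}
whenever $N\geq1$, $|F|\leq k$ and $\diam F\leq N$.

Given $M$ and $N$, call a set \textit{thin} if it is finite, nonempty, connected, and has capacity at most $MN$. Thin sets have diameter at most $CN$. Statements about thin sets are understood for $N$ larger than a constant depending on $M$.

\begin{lem}\label{cover}
Let $r$ be an integer with $N^{2/3}\leq r\leq N$. Every thin set can be covered by $CN/r$ balls of radius $3r$.
\end{lem}
\begin{proof}
Let $A$ be thin, and let $a_1,\dots,a_n$ be a maximal family of points of $A$ at mutual distances at least $3r$. The balls of radius $3r$ around these points cover $A$. We may assume $n\geq2$.

The sets $A_i:=\{x\in A\,;\,|x-a_i|\leq r\}$ are at mutual distances at least $r$. As $A$ is connected, $A_i$ contains points at each of the distances $0,\dots,r$ from $a_i$. By Lemma \ref{layers},
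$$
S:=\sum_i\capa(A_i)\geq cnr.
$$
Now apply \eqref{caplower} to $\mu=\sum_i\mathsf e_{A_i}$. This gives
$$
S\leq\capa(A)\,(1+Cr^{2-d}S)\leq MN+CN^{-1/3}S.
$$
For large $N$ we conclude that $S\leq2MN$, and so $n\leq CN/r$.
\end{proof}

Tile $\Z^d$ by boxes of side $L:=\lceil N^{2/3}\rceil$. The \textit{hull} of a thin set $A$ is the union of the boxes that meet $\bar A$. It lies within distance $CL$ of $A$, and by Lemma \ref{cover} it is a connected union of at most $CN^{1/3}$ boxes. Consequently:
\begin{itemize}
\item[(H1)] every hull has capacity at most $CN^{1/3}L^{d-2}$;
\item[(H2)] at most $e^{CN^{1/3}}$ hulls contain a given site, by the exponential bound on the number of lattice animals;
\item[(H3)] the event that $\cC(y)$ is thin, contains a given set, and has a given hull $K$ depends only on $\varphi|_K$.
\end{itemize}

\section{Decoupling and Local Modifications}\label{decoupling}
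The two estimates of this section apply to events that need not be monotone.

\begin{prop}\label{decouple}
Let $K_1,\dots,K_m$ be translates of hulls at mutual distances at least $D\geq L$, and let $E_i$ be an event depending only on $\varphi|_{K_i}$. Put $\rho:=CmN^{5/3}D^{-2}$, with $C$ large enough. If $\rho<1$, then
$$
\prod_i\PP(E_i)^{1/(1-\rho)}\leq\PP\Bigl(\bigcap_iE_i\Bigr)\leq\prod_i\PP(E_i)^{1/(1+\rho)}.
$$
\end{prop}
\begin{proof}
Write $g_{ij}$ for the restriction of $g$ to $K_i\times K_j$. For $i\neq j$, the strong Markov property gives $g_{ij}=H_{ij}g_{jj}$, where $H_{ij}(x,y)$ is the probability that the walk started at $x\in K_i$ hits $K_j$ and first does so at $y$. The matrix $H_{ij}$ is nonnegative, and by (H1) its row sums satisfy
$$
g\mathsf e_{K_j}(x)\leq CD^{2-d}\capa(K_j)\leq CN^{1/3}(L/D)^{d-2}\leq\rho/m.
$$
The square of the operator norm of $g_{ii}^{-1/2}g_{ij}g_{jj}^{-1/2}$ is the spectral radius of
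$$
g_{ij}g_{jj}^{-1}g_{ji}g_{ii}^{-1}=H_{ij}H_{ji},
$$
which is at most $(\rho/m)^2$. Thus for arbitrary vectors $a_i\in\R^{K_i}$,
$$
\sum_{i\neq j}|\langle a_i,g_{ij}a_j\rangle|
\leq\frac{\rho}{m}\sum_{i\neq j}\langle a_i,g_{ii}a_i\rangle^{1/2}\langle a_j,g_{jj}a_j\rangle^{1/2}
\leq\rho\sum_i\langle a_i,g_{ii}a_i\rangle.
$$
So the vectors $X_i=\varphi|_{K_i}$ satisfy $(1-\rho)\Sigma_0\leq\Sigma\leq(1+\rho)\Sigma_0$. We apply Theorem \ref{CDPthm} to the indicators of the events $E_i$.
\end{proof}

By a \textit{configuration} on a set $\Lambda$ we mean an assignment of a state, open or closed, to each of its sites.

\begin{prop}\label{surgery}
Let $2\leq|\Lambda|<\infty$, and let $E,E'$ be events determined by the configuration on $\Lambda$. Suppose that each configuration in $E$ can be turned into one in $E'$ by changing at most $b\geq1$ sites. Then
$$
\PP(E)\leq|\Lambda|^{Cb}\,\PP(E').
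$$
\end{prop}
\begin{proof}
\textbf{Step 1: } Fix $x\in\Lambda$ and a configuration $\sigma$ on $K:=\Lambda\setminus\{x\}$. We claim that, given $\sigma$, each state of $x$ has probability at least $|\Lambda|^{-C}$. The argument below works for every real $h$, so by the symmetry $(\varphi,h)\mapsto(-\varphi,-h)$ it suffices to treat the closed state. Put
$$
T:=|h|+\sqrt{2g(0,0)\log(4|\Lambda|+8d)}.
$$
Let $q$ be the density of $\varphi|_\Lambda$ given $\sigma$. Let $p$ be the density of $(\varphi+T)|_\Lambda$ given that $\varphi+T\geq h$ on $K$.

We check the hypothesis of Theorem \ref{Holley}. By \eqref{inverse}, the density $\gamma$ of $\varphi|_\Lambda$ satisfies $\gamma(a\vee a')\gamma(a\wedge a')\geq\gamma(a)\gamma(a')$. The density of $(\varphi+T)|_\Lambda$ is proportional to $\gamma(a)e^{T\langle\mathsf e_\Lambda,a\rangle}$, and the second factor is increasing in $a$. Finally, if $a\geq h$ on $K$ and $a'$ is compatible with $\sigma$, then $a\vee a'\geq h$ on $K$ and $a\wedge a'$ is compatible with $\sigma$. Hence $p$ dominates $q$, and
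\begin{equation}\label{domination}
\PP(\varphi_x<h\mid\sigma)\geq\PP\bigl(\varphi_x+T<h,\ \varphi+T\geq h\text{ on }K\bigr).
\end{equation}
By a union bound, with probability at least $1/2$ we have $|\varphi|\leq T-|h|$ on $K$ and at the neighbors of $x$. On this event $\varphi+T\geq h$ on $K$. Moreover, given the field off $x$, the probability that $\varphi_x+T<h$ is then at least $\PP(Z<-2T)$, with $Z$ standard normal. So the right side of \eqref{domination} is at least $\frac12\PP(Z<-2T)\geq|\Lambda|^{-C}$.

\textbf{Step 2: } By Step 1, changing one site reduces the probability of a configuration on $\Lambda$ by a factor of at most $|\Lambda|^C$. Assign to each configuration in $E$ one in $E'$ that differs from it in at most $b$ sites. Each configuration has at most $(|\Lambda|+1)^b$ preimages, and summing gives the result.
\end{proof}

\section{Sub-additivity}\label{subadd}
In this section we join two finite clusters into one, and use this to construct the norm $\nu$. Put
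$$
\alpha:=\tfrac{19}{20},\qquad\theta:=\tfrac{24}{25},\qquad\text{so that}\qquad\alpha<1-\alpha+\alpha^2<\theta.
$$

\begin{prop}\label{glue}
Let $F_1,F_2$ have at most $k$ points each and a point in common. If $N\geq1$ and $\diam(F_1\cup F_2)\leq N$, then
$$
u(F_1\cup F_2)\leq u(F_1)+u(F_2)+CN^\alpha.
$$
\end{prop}
\begin{proof}
We may assume that $0\in F_1\cap F_2$ and, by Lemma \ref{apriori}, that $N$ is large. Take $M$ as in \eqref{truncation}.

\textbf{Step 1: Fixing the hulls.} By \eqref{truncation} and (H2), there are hulls $K_1,K_2$ such that the events
$$
E_i:=\{\cC(0)\text{ is thin, contains }F_i,\text{ and has hull }K_i\}
$$
satisfy
\begin{equation}\label{Ei}
-\log\PP(E_i)\leq u(F_i)+CN^{1/3}\leq CN.
\end{equation}

\textbf{Step 2: Separating them.} Let $D:=\lceil N^{7/8}\rceil$. By Lemma \ref{cover}, each $K_i$ is covered by $CN/D$ balls of radius $CD$. So the number of $w\in\Z^d$ with $\dist(K_1,K_2+w)<D$ is at most
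$$
C(N/D)^2D^d\leq C(ND)^{d/2},
$$
where we used $d\geq4$ and $D\leq N$. Therefore there is a $w$ with
$$
|w|\leq C\sqrt{ND}\leq CN^{15/16}\qquad\text{and}\qquad\dist(K_1,K_2+w)\geq D.
$$
Let $E$ be the intersection of $E_1$ with the translate of $E_2$ by $w$. By (H3), Proposition \ref{decouple} applies, with $\rho\leq CN^{-1/12}$. Together with \eqref{Ei} it gives
\begin{equation}\label{E}
-\log\PP(E)\leq u(F_1)+u(F_2)+CN^{11/12}.
\end{equation}

\textbf{Step 3: Joining the clusters.} For each $z\in F_2$ choose a shortest lattice path from $z$ to $z+w$, and let $\Gamma$ be the union of these paths. On $E$ there are thin clusters $A_1\supset F_1$ and $A_2\supset F_2+w$. Every path ends in $A_2$, and the path from $0$ starts in $A_1$. So $U:=A_1\cup A_2\cup\Gamma$ is connected and contains $F_1\cup F_2$.

Open the sites of $\Gamma$ and close those of $\partial\Gamma\setminus U$. This changes at most $CN^{15/16}$ sites and makes $U$ a cluster. All the sets involved lie in a deterministic ball $\Lambda$ of radius $CN$. Apply Proposition \ref{surgery}, with $E'$ the event that $F_1\cup F_2$ lies in a cluster $U$ with $\bar U\subset\Lambda$. We get
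$$
u(F_1\cup F_2)\leq-\log\PP(E)+CN^{15/16}\log N.
$$
With \eqref{E} this proves the proposition.
\end{proof}

Taking $F_1=\{0,x\}$ and $F_2=\{x,x+y\}$, we obtain for all $x,y\in\Z^d$
\begin{equation}\label{two}
u(x+y)\leq u(x)+u(y)+C(1+|x|+|y|)^\alpha.
\end{equation}
More generally, if $m,s\geq1$ and $|v_1|,\dots,|v_m|\leq s$, then
\begin{equation}\label{many}
u\Bigl(\sum_iv_i\Bigr)\leq\sum_iu(v_i)+Cms^\alpha.
\end{equation}
To see this, add the vectors in pairs, then add the resulting sums in pairs, and so on. Round $j\geq1$ uses \eqref{two} at most $m2^{1-j}$ times, each time with an error at most $C(2^js)^\alpha$. These errors are summable because $\alpha<1$.

\begin{prop}\label{norm}
The limit $\nu(x):=\lim_{j\to\infty}2^{-j}u(2^jx)$ exists for every $x\in\Z^d$. It extends to a norm on $\R^d$, invariant under permutations and sign changes of the coordinates, and
\begin{equation}\label{nuu}
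\nu(x)\leq u(x)+C(1+|x|)^\alpha.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{two},
$$
2^{-j-1}u(2^{j+1}x)\leq2^{-j}u(2^jx)+C2^{-(1-\alpha)j}(1+|x|)^\alpha.
$$
A nonnegative sequence whose upward increments are summable converges. This gives the limit, and summing over $j$ gives \eqref{nuu}.

By \eqref{two} again, $\nu$ is subadditive, and by definition $\nu(2x)=2\nu(x)$. For integers $1\leq n\leq2^j$ it follows that
$$
2^j\nu(x)\leq\nu(nx)+(2^j-n)\nu(x)\leq2^j\nu(x),
$$
so $\nu(nx)=n\nu(x)$. The function $\nu$ inherits the lattice symmetries from $u$, and $c|x|\leq\nu(x)\leq C|x|$ by Lemma \ref{apriori}. It therefore extends by homogeneity to $\mathbb Q^d$, and by continuity to a norm on $\R^d$.
\end{proof}

\section{Upper Bound}\label{upper}
We now go in the opposite direction and cut one finite cluster into many. This will bound $\tau(F)$ from above. In this section
$$
s:=\lceil N^{19/20}\rceil,\qquad D:=\lceil N^{9/10}\rceil.
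$$
The next lemma is our substitute for the van den Berg--Kesten inequality.

\begin{lem}\label{cut}
Let $m\leq MN^{1/20}$, and let $y_i,z_i$ be sites with $|z_i-y_i|\leq s$ for $1\leq i\leq m$. Let $G$ be the event that $\cC(0)$ is thin and has connected subsets $\gamma_i\supset\{y_i,z_i\}$ at mutual distances greater than $D$. Then for large $N$,
$$
\PP(G)\leq\exp\Bigl(-\sum_iu(z_i-y_i)+CN^\alpha\Bigr).
$$
\end{lem}
\begin{proof}
\textbf{Step 1: Cutting.} Take a configuration in $G$. Put $A:=\cC(0)$ and $f_i:=\dist(\cdot,\gamma_i)$. Since $\capa(A)\leq MN$, Lemma \ref{layers} gives an integer $1\leq r_i\leq D/4$ with
$$
|A\cap\{f_i=r_i\}|\leq C(N/D)^3\leq CN^{3/10}.
$$
Close these sites, for every $i$. In all we close at most $CN^{7/20}$ sites, and none of them lies in any $\gamma_j$. The new cluster of $y_i$ contains $\gamma_i$ and is contained in $A\cap\{f_i<r_i\}$. So the new configuration belongs to the event
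$$
G':=\{\text{the }\cC(y_i)\text{ are thin, are at mutual distances }\geq D/2,\text{ and }z_i\in\cC(y_i)\text{ for all }i\}.
$$
If $G$ is not empty, then $|y_i|\leq CN$ for all $i$, and both $G$ and $G'$ are determined by the configuration in a ball of radius $CN$. Proposition \ref{surgery} gives
$$
\PP(G)\leq e^{CN^{7/20}\log N}\,\PP(G').
$$

\textbf{Step 2: Decoupling.} On $G'$, the hulls $K_i$ of the clusters $\cC(y_i)$ are at mutual distances at least $D/2-CL\geq D/4$. By (H2) there are at most $e^{CmN^{1/3}}$ choices for $(K_1,\dots,K_m)$. Fix one, and let $E_i$ be the event that $\cC(y_i)$ is thin, contains $z_i$, and has hull $K_i$. Then $\PP(E_i)\leq e^{-u(z_i-y_i)}$. Proposition \ref{decouple} applies with
$$
\rho\leq CN^{1/20}N^{5/3}N^{-9/5}=CN^{-1/12}.
$$
Since $\sum_iu(z_i-y_i)\leq Cms\leq CN$ by Lemma \ref{apriori}, it gives
$$
\PP\Bigl(\bigcap_iE_i\Bigr)\leq\exp\Bigl(-\sum_iu(z_i-y_i)+CN^{11/12}\Bigr).
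$$
We sum over the hulls. All three errors, $N^{7/20}\log N$, $mN^{1/3}$ and $N^{11/12}$, are at most $CN^\alpha$.
\end{proof}

\begin{prop}\label{skeleton}
Let $0\in F$, $2\leq|F|\leq k$, and $N:=\diam F$. There are $m\leq CN^{1-\alpha}$ vectors $v_i\in\Z^d$ with $|v_i|\leq s$ such that
\begin{align}
\sum_iu(v_i)&\leq u(F)+CN^\alpha,\label{sk1}\\
\St_\nu(F)&\leq\sum_i\nu(v_i)+CN^\alpha.\label{sk2}
\end{align}
If $F=\{0,x\}$, they also satisfy
\begin{equation}\label{sk3}
\Bigl|\sum_iv_i-x\Bigr|\leq CN^\alpha.
\end{equation}
\end{prop}
\begin{proof}
For bounded $N$ the single vector $v_1=0$ will do, so let $N$ be large.

\textbf{Step 1: Extracting separated paths.} Let $A\supset F$ be finite and connected. We construct a sequence of paths in $A$, called \textit{pieces}. The first piece is the single site $0$.

Treat the points $x\in F\setminus\{0\}$ one after another. For each of them fix a self-avoiding path $\pi_x$ in $A$ from $0$ to $x$, and repeat the following step as long as $x$ is at distance greater than $D$ from all existing pieces. Find the last vertex of $\pi_x$ within distance $D$ of an existing piece, and let $y$ be the next vertex. The new piece is the part of $\pi_x$ that starts at $y$ and stops when it first reaches distance $s$ from $y$, or when $\pi_x$ ends. We call it \textit{full} if it reaches distance $s$.

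The pieces are at mutual distances greater than $D$, so the procedure terminates. Denote them by $\gamma_1,\dots,\gamma_m$, and their starting points by $y_1,\dots,y_m$. They have the following properties.
\begin{itemize}
\item[(a)] Each $\gamma_i$ lies within distance $s$ of $y_i$. At most $k$ pieces are not full.
\item[(b)] For $i\geq2$, the point $y_i$ is at distance $D+1$ from an earlier piece.
\item[(c)] If $\gamma_i$ and $\gamma_{i+1}$ were taken from the same path $\pi_x$, then $\dist(y_{i+1},\gamma_i)=D+1$. Indeed, from $y_i$ onwards, $\pi_x$ stays at distance greater than $D$ from $\gamma_1,\dots,\gamma_{i-1}$.
\item[(d)] Every point of $F$ is within distance $D$ of a piece. If $F=\{0,x\}$, then $x$ is within distance $D$ of the last piece.
\end{itemize}
In the situation of (c), let $z_i$ be a point of $\gamma_i$ at distance $D+1$ from $y_{i+1}$. For all other $i$, let $z_i:=y_i$. Put $v_i:=z_i-y_i$.

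Now form a graph from the following segments: all the segments $[y_i,z_i]$; the segments $[z_i,y_{i+1}]$ in the situation of (c); for the first piece taken from each $\pi_x$, a segment from its starting point to the starting point of the earlier piece in (b); and for each point of $F$, a segment to the starting point of the piece in (d). This graph is connected, and $F$ is among its vertices. Its edges other than the $[y_i,z_i]$ have total length at most $C(mD+s)$. Hence
\begin{equation}\label{geom}
\St_\nu(F)\leq\sum_i\nu(v_i)+C(mD+s).
\end{equation}
If $F=\{0,x\}$, the pieces form a single chain from $0$ to $x$, and summing along it gives
\begin{equation}\label{geom2}
\Bigl|\sum_iv_i-x\Bigr|\leq C(mD+s).
\end{equation}

\textbf{Step 2: Bounding the number of pieces.} Take $M$ as in \eqref{truncation}. The event that $\cC(0)$ is thin and contains $F$ has probability at least $\frac34\tau(F)$. On this event apply Step 1 to $A=\cC(0)$, making all choices by a fixed rule.

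Suppose that there are at least $m_0:=\lceil M'N^{1/20}\rceil$ full pieces. The endpoints of $m_0$ of them can be chosen in at most $(CN)^{2dm_0}$ ways. By Lemma \ref{apriori}, $u(v)\geq c_1s$ whenever $|v|=s$ and $N$ is large, with $c_1>0$ independent of $M'$. Apply Lemma \ref{cut} with $\max(M,M'+1)$ in place of $M$. It shows that this case has probability at most
$$
\exp\bigl(-c_1M'N+C(M')N^\alpha\bigr).
$$
Since $u(F)\leq CN$, we can fix $M'$ so that this is at most $\frac14\tau(F)$ for all large $N$.

\textbf{Step 3: Choosing the skeleton.} With probability at least $\frac12\tau(F)$, the cluster $\cC(0)$ is thin, contains $F$, and produces $m\leq m_0+k$ pieces. The data $(m,(y_i,z_i)_{i\leq m})$ then take at most $\exp(CN^{1/20}\log N)$ values. So one value occurs with probability at least $\tau(F)\exp(-CN^{1/20}\log N)$. When it occurs, so does the corresponding event $G$ of Lemma \ref{cut}, and that lemma yields \eqref{sk1}. Since $mD+s\leq CN^\alpha$, the bounds \eqref{geom} and \eqref{geom2} give \eqref{sk2} and \eqref{sk3}.
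\end{proof}

\begin{thm}\label{upperthm}
If $2\leq|F|\leq k$ and $N=\diam F$, then $\tau(F)\leq\exp(-\St_\nu(F)+CN^\theta)$.
\end{thm}
\begin{proof}
Translate $F$ so that $0\in F$. By \eqref{sk2}, \eqref{nuu} and \eqref{sk1},
$$
\St_\nu(F)\leq\sum_iu(v_i)+Cms^\alpha+CN^\alpha\leq u(F)+CN^{1-\alpha+\alpha^2}.\qedhere
$$
\end{proof}

\section{Lower Bound}\label{lower}
Sub-additivity bounds $u(2x)$ by approximately $2u(x)$. To reverse this inequality, we take a skeleton for $2x$ and glue half of its increments back together.

\begin{lem}\label{half}
For every $x\in\Z^d\setminus\{0\}$ we have $u(x)\leq\frac12u(2x)+C|x|^\theta$.
\end{lem}
\begin{proof}
Apply Proposition \ref{skeleton} to $F=\{0,2x\}$, so that $N=2|x|$. Consider the polytope
$$
\Bigl\{\lambda\in[0,1]^m\,;\ \sum_i\lambda_iv_i=\tfrac12\sum_iv_i,\quad\sum_i\lambda_iu(v_i)=\tfrac12\sum_iu(v_i)\Bigr\}.
$$
It contains $(\frac12,\dots,\frac12)$, so it has a vertex $\lambda$. As there are only $d+1$ equations, at most $d+1$ coordinates of this vertex lie in $(0,1)$. Let $J:=\{i\,;\,\lambda_i=1\}$ and $x':=\sum_{i\in J}v_i$. By \eqref{sk3}, by \eqref{sk1}, and because $u\geq0$,
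$$
|x-x'|\leq CN^\alpha\qquad\text{and}\qquad\sum_{i\in J}u(v_i)\leq\tfrac12u(2x)+CN^\alpha.
$$
Inequality \eqref{many} now gives
$$
u(x')\leq\tfrac12u(2x)+CN^\alpha+Cms^\alpha\leq\tfrac12u(2x)+CN^\theta,
$$
and this is trivially true if $J$ is empty. Finally, $u(x)\leq u(x')+CN^\alpha$ by \eqref{two} and Lemma \ref{apriori}.
\end{proof}

\begin{thm}\label{lowerthm}
If $2\leq|F|\leq k$ and $N=\diam F$, then $\tau(F)\geq\exp(-\St_\nu(F)-CN^\theta)$.
\end{thm}
\begin{proof}
Iterating Lemma \ref{half} gives
$$
u(x)\leq2^{-j}u(2^jx)+C|x|^\theta\sum_{i<j}2^{-(1-\theta)i}.
$$
Letting $j\to\infty$, and enlarging $C$ to cover $x=0$, we obtain
\begin{equation}\label{unu}
u(x)\leq\nu(x)+C(1+|x|)^\theta\qquad\text{for all }x\in\Z^d.
\end{equation}
Take an optimal Steiner tree for $F$ with at most $2k-3$ edges. Its diameter is at most $CN$. Move each vertex to a nearest lattice site, which changes the length by at most $C$. Let $V\supset F$ be the new vertex set, and let $w_1,w_2,\dots$ be the new edge vectors. Order the edges so that each one after the first shares a vertex with an earlier one, and add them one at a time using Proposition \ref{glue}. By \eqref{unu},
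$$
u(F)\leq u(V)\leq\sum_ju(w_j)+CN^\alpha\leq\St_\nu(F)+CN^\theta.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part II is the combination of Theorems \ref{upperthm} and \ref{lowerthm}, and the first claim of Part I is the case $k=2$.

Averaging $x$ over the sign changes of all coordinates but one shows that $\nu(x)\geq\nu(e_1)|x|_\infty$. The second claim of Part I therefore follows from
$$
\tau(\{0,Ne_1\})\leq R(N)\leq\sum_{|x|_\infty=N}\tau(\{0,x\}).
$$

All our constants are uniform on the compact set of levels fixed in Section \ref{prelim}. For fixed $x\in\Z^d$, the function $\tau_h(\{0,x\})$ is the sum, over finite connected $A\supset\{0,x\}$, of the probability that $A$ is a cluster. Each term is continuous in $h$. Only finitely many of these sets have capacity below a given bound, by Lemma \ref{layers}. So the series converges locally uniformly in $h$, by Theorem \ref{PSthm}. By Part I, $\nu_h(x)$ is then a locally uniform limit of the continuous functions $-n^{-1}\log\tau_h(\{0,nx\})$. Continuity in $h$ extends to all $x\in\R^d$ by homogeneity and the bound $\nu_h\leq C|\cdot|$.
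\end{proof}

\section{The Shape of a Large Finite Cluster}\label{shape}
In this last section we pass from finitely many points to the whole cluster. We use the following consequence of the theorems of Blaschke and Go\l\k{a}b, applied to optimal Steiner trees.

\begin{itemize}
\item[($*$)] If finite sets $F_n$ converge to $K$ in $\mathcal K$ and $a:=\liminf_n\St_\nu(F_n)$ is finite, then $K$ is contained in a continuum $K'$ with $\mathcal H^1_\nu(K')\leq a$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{ldp}]
The same two theorems show that $I$ has compact sublevel sets. The measures $\mu_N$ are exponentially tight, by Theorem \ref{PSthm} and Lemma \ref{layers}. It therefore suffices to prove the upper and lower bounds for small closed balls $B(K,\delta)$ in $\mathcal K$.

\textbf{Step 1: Upper bound.} If $K$ is disconnected or does not contain $0$, then $\mu_N(B(K,\delta))=0$ for small $\delta$ and large $N$.

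Let $K$ be a continuum containing $0$, and let $0<a<I(K)$. By ($*$) there is a finite set $F\subset K$ with $\St_\nu(F)>a$. If $N^{-1}\cC(0)\in B(K,\delta)$, then $\cC(0)$ contains a site within distance $\delta N$ of each point of $NF$. There are polynomially many choices for these sites, and each choice has Steiner length at least $N(\St_\nu(F)-C|F|\delta)$. For small $\delta$, Theorem \ref{upperthm} thus gives
$$
\limsup_{N\to\infty}N^{-1}\log\mu_N(B(K,\delta))\leq-a.
$$

\textbf{Step 2: Lower bound.} Let $I(K)<\infty$ and $\delta>0$. We claim that there are $\eta>0$ and a finite set $F\subset K$, containing $0$ and $\delta$-dense in $K$, such that
\begin{equation}\label{gap}
\St_\nu(F\cup\{z\})\geq I(K)+\eta\qquad\text{whenever }\delta\leq\dist(z,K)\leq2\delta.
\end{equation}
Otherwise we could let $F$ tend to $K$ and $\eta$ tend to zero. By ($*$) we would obtain a point $z$ with $\dist(z,K)\geq\delta$ and a continuum $K'\supset K\cup\{z\}$ with $\mathcal H^1_\nu(K')\leq\mathcal H^1_\nu(K)$. This is impossible, because the part of $K'$ within distance $\delta/2$ of $z$ has positive length and is disjoint from $K$.

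Let $F_N$ be obtained by rounding the points of $NF$ to the lattice. Since $\St_\nu(F)\leq I(K)$, Theorem \ref{lowerthm} (or Lemma \ref{apriori}, if $F=\{0\}$) gives
$$
\tau(F_N)\geq e^{-NI(K)-o(N)}.
$$
Suppose that a finite cluster contains $F_N$ and leaves the $2\delta N$-neighborhood of $NK$. For large $N$ it then contains a site whose distance from $NK$ lies in $[\delta N,2\delta N]$. By \eqref{gap}, Theorem \ref{upperthm} and a union bound, this has probability at most $e^{-N(I(K)+\eta)+o(N)}$, which is negligible compared with $\tau(F_N)$. For large $N$, every other finite cluster containing $F_N$ belongs to $B(K,2\delta)$ after rescaling. Hence
$$
\liminf_{N\to\infty}N^{-1}\log\mu_N(B(K,2\delta))\geq-I(K).\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

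\bibitem{AT} L.~Ambrosio and P.~Tilli. \emph{Topics on Analysis in Metric Spaces}. Oxford University Press, 2004.

\bibitem{BLM} J.~Bricmont, J.~L. Lebowitz and C.~Maes. Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Stat. Phys.} 48 (1987).

\bibitem{dBE} N.~G. de Bruijn and P.~Erd\H{o}s. Some linear and some quadratic recursion formulas II. \emph{Indag. Math.} 14 (1952).

\bibitem{CCGKS} J.~T. Chayes, L.~Chayes, G.~R. Grimmett, H.~Kesten and R.~H. Schonmann. The correlation length for the high-density phase of Bernoulli percolation. \emph{Ann. Probab.} 17 (1989).

\bibitem{CDP} W.-K. Chen, N.~Dafnis and G.~Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280 (2015).

\bibitem{Cou} O.~Couronn\'e. A large deviation result for the subcritical Bernoulli percolation. \emph{Ann. Fac. Sci. Toulouse Math.} 14 (2005).

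\bibitem{DPR} A.~Drewitz, A.~Pr\'evost and P.-F. Rodriguez. The sign clusters of the massless Gaussian free field percolate on $\Z^d$, $d\geq3$ (and more). \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{DGRS} H.~Duminil-Copin, S.~Goswami, P.-F. Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.} 172 (2023).

\bibitem{GRS} S.~Goswami, P.-F. Rodriguez and F.~Severo. On the radius of Gaussian free field excursion clusters. \emph{Ann. Probab.} 50 (2022).

\bibitem{KMV} K.~Kalbasi, T.~S. Mountford and F.~G. Viens. Anderson polymer in a fractional Brownian environment: asymptotic behavior of the partition function. arXiv:1602.05491.

\bibitem{KS} Y.~Kovchegov and S.~Sheffield. Linear speed large deviations for percolation clusters. \emph{Electron. Commun. Probab.} 8 (2003).

\bibitem{Law} G.~F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

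\bibitem{Mui} S.~Muirhead. A sprinkled decoupling inequality for Gaussian vectors and applications. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{PS} C.~Panagiotis and F.~Severo. Analyticity of Gaussian free field percolation observables. \emph{Comm. Math. Phys.} 396 (2022).

\bibitem{Pre} C.~J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).

\bibitem{RS} P.-F. Rodriguez and A.-S. Sznitman. Phase transition and level-set percolation for the Gaussian free field. \emph{Comm. Math. Phys.} 320 (2013).

\end{thebibliography}

\end{document}
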